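\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\bD{\mathbb D}
\def\PV{\mathcal{PV}}\def\HV{\mathcal{HV}}
\def\cC{\mathcal C}\def\cE{\mathcal E}\def\cG{\mathcal G}\def\cK{\mathcal K}
\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cY{\mathcal Y}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fm{\mathfrak m}
\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\de{\delta}\def\ep{\epsilon}
\def\la{\lambda}\def\Om{\Omega}\def\Th{\Theta}\def\pd{\partial}
\def\d{{\rm d}}\def\red{{\rm red}}\def\id{{\rm id}}\def\MHM{{\rm MHM}}
\def\ls{\lesssim}\def\sm{\setminus}
\renewcommand{\Re}{\operatorname{Re}}
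\begin{document}
\title{Mixed Hodge modules of vanishing cycles\\ for symmetric obstruction theories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Brav, Bussi, Dupont, Joyce and Szendr\H oi constructed a mixed Hodge module on every oriented d-critical locus. We show that local potentials are not needed for this. Let $\al$ be an almost closed 1-form on a smooth $\C$-scheme $U$, with zero scheme $X$. There are four results.

\smallskip\noindent(a) The form $\al$ has an approximate primitive whose leading term, on a suitable blow-up, is algebraic.

\smallskip\noindent(b) This leading term defines a self-dual mixed Hodge module $\HV_{U,\al}$ on $X$, with Euler characteristic the Behrend function. For $\al=\d f$ it is the module of vanishing cycles of $f$.

\smallskip\noindent(c) $\HV_{U,\al}$ is invariant under stabilization, and a symmetry of $\al$ fixing $X$ acts on it by its determinant.

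\smallskip\noindent(d) These modules glue on every $\C$-scheme with an oriented symmetric obstruction theory. The same construction gives the known module on an oriented d-critical locus.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A d-critical locus $(X,s)$, in the sense of Joyce \cite{Joyc}, is a $\C$-scheme covered in a compatible way by critical loci of functions $f:U\to\C$. Brav, Bussi, Dupont, Joyce and Szendr\H oi \cite[Th.~6.9]{BBDJS} proved that, given an orientation, the vanishing cycles of these functions glue to a perverse sheaf and a mixed Hodge module on $X$. The pointwise Euler characteristic is the Behrend function $\nu_X$, so one obtains a Hodge-theoretic refinement of Donaldson--Thomas invariants.

The numerical theory of Behrend \cite{Behr} needs only a \emph{symmetric obstruction theory} on $X$. Then $X$ is locally the zero scheme of a 1-form $\al$ which is \emph{almost closed}, meaning that $\d\al$ vanishes on $X$. Pandharipande and Thomas \cite{PaTh} showed that such an $X$ need not be a critical locus, even locally. So there may be no function whose vanishing cycles one could take. Joyce \cite[\S 1]{Joyc} reports unsuccessful attempts to work in this generality, and expresses the belief that it cannot be done.

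We construct the mixed Hodge module in this generality. The results are Theorems \ref{thmA}, \ref{thmB}, \ref{thmC} and \ref{thmD}.
\begin{itemize}
\item[(a)] To $\al$ we attach an \emph{energy} $e:U\to[0,\infty)$, the largest value of $\al$ on a class of Lipschitz vector fields. Theorem \ref{thmA} shows that the region of $U\times\C_\hbar$ where $e/|\hbar|$ is bounded is a Zariski open set in a blow-up. On its special fibre $V$, the integral of $\al/\hbar$ along arcs is a well-defined algebraic function $\bar f$.
\item[(b)] Applying nearby cycles, direct image and vanishing cycles to $(V,\bar f)$ gives a complex of mixed Hodge modules $\HV_{U,\al}$ on $X$. In general $V$ is neither proper nor affine over $X$. Nevertheless, Theorem \ref{thmB} shows that $\HV_{U,\al}$ is self-dual and is a single mixed Hodge module, with Euler characteristic $\nu_X$.
\item[(c)] Theorem \ref{thmC} gives the symmetry and stabilization properties needed for gluing. It extends \cite[Th.~3.1]{BBDJS} to almost closed forms.
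\item[(d)] Theorem \ref{thmD} is the main result. It constructs a mixed Hodge module on every scheme with an oriented \emph{almost d-critical structure}. Both d-critical structures and symmetric obstruction theories give such structures. In the first case we recover the module of \cite{BBDJS}.
\end{itemize}

The closest earlier work is \cite{BBDJS} and the independent construction of Kiem and Li \cite{KiLi}. These have been extended to Artin stacks \cite{BBBJ} and to a relative setting \cite{KKPS}, and reproved using a stack of Darboux charts \cite{HHR}. All of these papers require local potentials. One property of the module in \cite{BBDJS}, its strong polarization, is not extended here; see Remark \ref{remend}.

Several ideas below are borrowed. The gluing in \S\ref{s6} follows \cite{BBDJS}, and the definition in \S\ref{s4} is modelled on Verdier specialization \cite{Verd}. Lipschitz vector fields were brought into equisingularity theory by Mostowski \cite{Most}. Poincar\'e lemmas proved by Lipschitz retractions are due to Valette \cite{Vale}. The iterated norms in \S\ref{s32} imitate a construction from the theory of Lipschitz selections \cite{FeSh}.

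\medskip\noindent{\bf Conventions.} Schemes are separated and of finite type over $\C$. The coefficient ring $A$ is $\Z$ or a field. We write $a\ls b$ or $a=O(b)$ if $|a|\le Cb$ with $C$ locally uniform, and $a\approx b$ if $a\ls b\ls a$. We write $a=o(b)$ \emph{at} $x$ if $a/b\to0$ at $x$. If no limit is indicated, this is meant at every point of $X$. Bounds on derivatives of Lipschitz functions hold almost everywhere.

\section{Background material}

\subsection{Almost closed 1-forms}\label{s21}

A \emph{chart} $(U,\al)$ consists of a smooth connected affine scheme $U\subset\C^n$, on which the first $d=\dim U$ coordinates $y_1,\dots,y_d$ are \'etale, and a 1-form $\al=\sum\al_i\d y_i$ with $\d\al\in I\Om^2_U$. Here $I=(\al_1,\dots,\al_d)$ is the ideal of the zero scheme $X$. We identify tangent spaces with $\C^d$, and put $\nabla_v\al=\sum v_j(\pd_j\al_i)\d y_i$. There is a bundle map $\Th:\Lambda^2TU\to TU$ with
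\begin{equation}\label{eqTh}
(\nabla_v\al)(v')-(\nabla_{v'}\al)(v)=\d\al(v,v')=\al(\Th(v,v')).
\end{equation}
We write $\al\equiv\al'$ if $\al-\al'\in I^2\Om^1_U$. The \emph{stabilizations} of $(U,\al)$ are the charts $(U\times\C^k,\al+\d q)$, where $q=\frac12(z_1^2+\dots+z_k^2)$.

The Hessian $H_\al=\nabla\al|_X$ is symmetric. So the complex $\cE_\al=[TU|_X\to T^*U|_X]$ with differential $H_\al$, together with its map $(\al,\id)$ to $[I/I^2\to T^*U|_X]$, is a symmetric obstruction theory. It depends only on $\al$ modulo $\equiv$. We use two results of Behrend \cite[\S\S 3--4]{Behr}.
\begin{itemize}
\item[(B1)] Every symmetric obstruction theory on a scheme is Zariski locally isometric to some $\cE_\al$.
\item[(B2)] The limit of the graphs of $\al/\hbar$ as $\hbar\to0$ is a conic Lagrangian cycle $\cC=\sum_Zm_Z[\overline{T^*_ZU}]$, and $\nu_X=\sum_Z(-1)^{\dim Z}m_Z\,{\rm Eu}_{\bar Z}$.
\end{itemize}

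\subsection{Lipschitz geometry}

\begin{thm}[Fefferman--Shvartsman {\cite[Th.~1.1]{FeSh}}]\label{thmFS}
Assign a nonempty compact convex subset of $\R^m$ to each point of a metric space. If there is an $L$-Lipschitz selection on every subset with at most $2^m$ points, then there is a $\ga L$-Lipschitz selection on the whole space, where $\ga$ depends only on $m$.
\end{thm}

\begin{thm}[Valette's Lipschitz conic structure {\cite[\S 3]{Vale}}]\label{thmV}
Let $T_1,\dots,T_k$ be subanalytic germs at $0\in\R^n$. On a small closed ball $B$ there is a subanalytic homotopy $h_s:B\to B$ from $h_0=0$ to $h_1=\id$, such that $h_s$ is $Cs$-Lipschitz and $|\pd_sh_s(p)|\le C|p|$. For $s>0$, the map $h_s:B\to sB$ is a bi-Lipschitz homeomorphism taking $T_i\cap B$ onto $T_i\cap sB$.
\end{thm}

\begin{cor}\label{corV}
Let $T\subseteq\R^n$ be an open subanalytic cone, and let $W=W_1,W_2,\dots,W_k\ge0$ be subanalytic Lipschitz functions vanishing at $0$. Near $0$ there is a subanalytic contraction $h_s$, preserving $T$ for $s>0$, which satisfies the two bounds above and
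\[
s^NW_i\ls W_i\circ h_s\ls W_i\qquad\text{for some $N$.}
\]
Moreover:
\begin{itemize}
\item[\rm(i)] If $\be$ is a bounded $C^1$ 1-form on $T$ with $\d\be\ls W$, then the function $u(p)=\int_0^1\be(\pd_sh_s(p))\,\d s$ is locally Lipschitz and $\d u-\be\ls|p|W$.
\item[\rm(ii)] If $g$ is locally Lipschitz on $T\cap\{W>0\}$, tends to $0$ at $0$, and has $|\d g|\le\ep W$, then $g\ls\ep|p|W$.
\end{itemize}
\end{cor}

\begin{proof}
Apply Theorem \ref{thmV} in $\R^n\times\R^k$ to the graph of $(W_i)$, its part over $T$, and the last $k$ coordinate hyperplanes. Restrict the homotopy to the graph. There $W_i$ is the distance to an invariant hyperplane. The Lipschitz constant of $h_s^{-1}$ is a subanalytic function of $s$, hence is $O(s^{-N})$. This gives the inequalities. Part (i) is Stokes' theorem on the surface swept out by a short segment. Part (ii) follows by integrating along $h_s(p)$.
\end{proof}

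\subsection{Perverse sheaves and mixed Hodge modules}\label{s23}

We use Saito's algebraic mixed Hodge modules \cite{Sait}. The realization functor is conservative, and a complex whose realization is perverse is a mixed Hodge module. A morphism between the underlying perverse sheaves of two modules lifts if it does so \'etale locally.

As in \cite[\S\S 2.9--2.10]{BBDJS}, $\MHM(X;T_s,N)$ is the category of modules with monodromy, $\bD^T$ is its duality, and $\HV_{U,f}$ is the module of vanishing cycles of $f$. The functors $\psi,\phi$ are shifted to preserve perverse sheaves, so that $\phi_f=R\Gamma_{\{\Re f\ge0\}}(-)|_{f=0}$.

Let $P$ be an algebraically constructible complex on $U$, and $Z$ a stratum of an adapted Whitney stratification. Take a generic $(x,\xi)\in T^*_ZU$, and a holomorphic $\varphi$ with $\varphi(x)=0$, $\d\varphi(x)=\xi$ and $\varphi|_Z$ Morse at $x$. The \emph{Morse group} of $P$ along $Z$ is $(R\Gamma_{\{\Re\varphi\ge0\}}P)_x$. If for every $Z$ it is $A^{m_Z}$ in degree $0$, then $P$ is perverse, and its pointwise Euler characteristic is $\sum(-1)^{\dim Z}m_Z{\rm Eu}_{\bar Z}$. See \cite[Ch.~IX, \S 10.3]{KaSc} and \cite[Ch.~5--6]{Schu}.

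\section{The leading term of an almost closed 1-form}

Fix a chart $(U,\al)$. We assume $\al\ne0$ in the proofs of this section and the next. For $\al=0$ one takes $e=u=0$ and $\cY=U\times\C$ below.

\begin{dfn}
A vector field $v:U\sm X\to\C^d$ is \emph{admissible} if
\[
|v(p)-v(p')|\le|p-p'|,\qquad|v|\le1,\qquad|\nabla_v\al|\le|\al|.
\]
The \emph{energy} is $e(p)=\sup|\al_p(v(p))|$, taken over all admissible $v$. We put $e=0$ on $X$.
\end{dfn}

For example, $\al=\d(y_1^2+y_2^{100})$ has $e\approx|y_1|^2+|y_2|^{100}$. For an ideal $\fa$ with chosen generators $a_i$, write $|\fa|=(\sum|a_i|^2)^{1/2}$.

\begin{thm}\label{thmA}
{\bf(a)} We have $|\al|^2\ls e$, $\ e=o(|\al|)$ and $\d e\ls|\al|$.

\smallskip\noindent{\bf(b)} There are $N\ge1$ and ideals $\fa,\fb\subseteq\cO_U$, with zero sets contained in $X$, such that $e\approx\hat e:=(|\fa|/|\fb|)^{1/N}$.

\smallskip\noindent{\bf(c)} Near each point of $X$ there is a Lipschitz function $u$, with values in $\C$, such that $u=O(e)$ and $\d u-\al=o(|\al|)$. For every holomorphic arc $\ga$ which starts on $X$ and is not contained in $X$, it satisfies
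\begin{equation}\label{eqarc}
u(\ga(\tau))=\textstyle\int_0^\tau\ga^*\al+o\bigl(e(\ga(\tau))\bigr).
\end{equation}

\noindent{\bf(d)} There is a $\C^*$-equivariant projective morphism $\cY\to U\times\C_\hbar$, with $\cY$ normal, which is an isomorphism over $\hbar\ne0$ and has the following properties. The function $e/|\hbar|$ is locally bounded on a Zariski open set $\cY^\circ$, and tends to $\infty$ on its complement. The functions $u/\hbar$ extend continuously to $V=\cY^\circ\cap\{\hbar=0\}$. Their boundary values define a function $\bar f:V\to\C$ with algebraic graph.
\end{thm}

We call $\cY$ a \emph{model}, and any $u$ satisfying (c) and (d) an \emph{approximate primitive}. By \eqref{eqarc}, $\bar f$ does not depend on $u$. Taking $\hbar=e$, we see that two approximate primitives differ by $o(e)$.

\subsection{Part (a): first properties of the energy}

A small multiple of a cut-off of $\bar\al$ is admissible, so $|\al|^2\ls e\le|\al|$. For admissible $v$ and a unit vector $v'$, equation \eqref{eqTh} gives
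\[
\pd_{v'}(\al(v))=(\nabla_v\al)(v')+\d\al(v',v)+\al(\pd_{v'}v)\ls|\al|.
\]
Hence $\d e\ls|\al|$. Corollary \ref{corV}(ii) now gives $e(p)\ls|p-x|\,|\al(p)|$ near each $x\in X$. This proves (a).

\begin{lem}\label{leme}
Up to $\approx$, the energy near $X$ is preserved by local biholomorphisms, and depends only on $\al$ modulo $\equiv$. The energy of $\al+\d q$ is $\approx e+|z|^2$. If $H_\al(x)=0$, then $|\al|^2=o(e)$ at $x$.
\end{lem}

\begin{proof}
Up to a constant factor, admissibility is preserved by cutting off, by changing coordinates, and by changing $\al$ modulo $I^2$. The last operation changes $\al(v)$ by $O(|\al|^2)=O(e)$.

For $\al+\d q$, the lower bound follows from (a) and the fields $(v,0)$. Restricting admissible fields gives the upper bound on $z=0$. Moving off $z=0$ adds at most $O(|z||\al|+|z|^2)=O(e+|z|^2)$, by (a).

Finally, let $H_\al(x)=0$ and $L\gg0$. Then $L\bar\al$, cut off on a ball about $x$ of radius $\ll1/L$, is admissible.
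\end{proof}

\subsection{Part (b): the energy is algebraic}\label{s32}

For $p\in U\sm X$ define norms on $\C^d$ by $\|v\|_{0,p}=\max(|v|,|\nabla_v\al|/|\al(p)|)$ and
\begin{equation}\label{eqnorm}
\|v\|_{k+1,p}=\max\Bigl(\|v\|_{k,p},\ \sup_{p'\ne p}\,\inf_{v'}\,\max\Bigl(\|v'\|_{k,p'},\frac{|v-v'|}{|p-p'|}\Bigr)\Bigr).
\end{equation}
By induction, an admissible field has $\|v(p)\|_{k,p}\le1$ for all $k,p$. In particular the norms are finite. Fix $k=4^d$ and put $e'(p)=\sup_v|\al_p(v)|/\|v\|_{k,p}$. This function is semialgebraic, and $e\le e'$.

Conversely, suppose $\|v\|_{k,p}\le1$. Given at most $k$ further points, join them and $p$ by a minimal spanning tree. Use \eqref{eqnorm} to carry $v$ outwards along the edges. This gives vectors with $\|\cdot\|_0\le1$ which are 1-Lipschitz along edges. They are $k$-Lipschitz on the whole set, since each edge on the path between two vertices is no longer than their distance. Apply Theorem \ref{thmFS} to the set $\{v\}$ at $p$ and the unit balls of $\|\cdot\|_0$ elsewhere. It shows that a fixed multiple of $v$ extends to an admissible field. Hence $e\approx e'$.

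Now let $K\supset\C$ be an algebraically closed field with a nontrivial valuation which is trivial on $\C$. The same formulae, with maximum norms, can be read on $K$-points. Suppose first that $K$ is the field of algebraic Puiseux series, whose points are semialgebraic arcs. By semialgebraic choice and induction, the suprema and infima are attained, and they compute the orders of the real functions along arcs. So $e'$ is definable in the language of valued fields, with parameters in $\C$.

We use Robinson's quantifier elimination for such fields \cite[Th.~7.1]{HHM}. It gives $N\ge1$ and finitely many rational functions $g_i$ with the following property. Off a proper Zariski closed set we have $e'^N=|g_i|$, where the index $i$ is determined by which of the inequalities $|g_j|\le1$ hold.

Choose a smooth projective modification $Y_1\to U$ on which all $g_j$ are morphisms to $\mathbb P^1$. All arcs off the closed set which tend to a given point of $Y_1$ have the same index $i$. By curve selection, $e^N\approx|g_i|$ near that point. So $e^N$ is comparable to the local equations of a Cartier divisor on $Y_1$. Writing this divisor as a difference of globally generated ones, we find nonzero ideals with $|\fa_1|\approx e^N|\fb_1|$.

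It remains to remove the zeros outside $X$. Put
\[
\fa=\textstyle\sum_{l\ge0}I^l\cdot(\text{derivatives of order $\le l$ of elements of }\fa_1),
\]
and define $\fb$ similarly. Both contain a power of $I$. Let $B_p$ be the ball of radius $c|\al(p)|$ about $p$, with $c$ small. Taylor's formula and Cauchy's estimates give $|\fa(p)|\approx\sup_{B_p}|\fa_1|$ and $|\fb(p)|\approx\sup_{B_p}|\fb_1|$. By (a), $e\approx e(p)$ on $B_p$. This proves (b).

It follows that
\begin{equation}\label{eqK}
e'(p)^N=|\fa(p)|/|\fb(p)|\qquad\text{for all integral $K$-points $p$ outside $X$,}
\end{equation}
when $K$ is the Puiseux field. This is a first-order statement with parameters in $\C$. By quantifier elimination it holds for every $K$ as above.

\subsection{Logarithmic estimates}

Let $Y\to U$ be a log resolution of $\fa\fb I$, obtained by blowing up an ideal with zero set in $X$. Multiply $\fa$ and $\fb$ by this ideal, which does not change $\hat e$. Let $E=\bigcup E_j$ be the reduced preimage of $X$, with local equations $t_j$. Then $\hat e$ is a positive smooth multiple of $\prod|t_j|^{D_j}$, for rational numbers $D_j>0$.

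For $x\in X$ put $r=|\cdot-x|$. Let $Y_x\to Y$ be a further such resolution, on which $\fm_x$ is principal. Write $|\cdot|_{\log}$ for the norm of a form in a logarithmic frame. The next proposition says that $\al$ is closed to leading order.

\begin{prop}\label{proplog}
On $Y$ and on $Y_x$ we have $|\al|_{\log}\ls e$. On $Y_x$ we have $|\d\al|_{\log}\ls re$.
\end{prop}

\begin{proof}
It suffices to compare orders along each component of the divisor. Extend the valuation of such a component to an algebraic closure $K$ of $\C(U)$. Let $p_0\in U(K)$ be the generic point. A logarithmic vector field $\pd$ is a derivation with $|\pd a|\le|a|$ on $\C(U)$. The same inequality holds on $K$, since all ramification is tame.

For integral $p\in U(K)$ put $v(p)=(\pd y_i(p))_i$, and put $v(p)=0$ otherwise. Then $|v(p)-v(p')|\le|p-p'|$ and $|v|\le1$. By the chain rule, $|\nabla_v\al|=\max_i|\pd(\al_i(p))|\le|\al(p)|$. So $v$ is admissible over $K$, and $\|v(p_0)\|_{k,p_0}\le1$ by induction. Hence $|\al(\pd)|\le e'(p_0)$. With \eqref{eqK} this is the first estimate.

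Differentiating gives $|\d\al|_{\log}\ls e$. So it remains to treat components which map to $x$. Choose $c\in K$ with $|c|=|p_0-x|<1$. Let $v,v'$ come from two logarithmic vector fields $\pd,\pd'$. On the ball $|p-x|\le|c|$ we have $|v|,|v'|\le|c|$. Define $v''=\Th(v,v')/c$ on this ball, and $v''=0$ outside. Then $|v''|\le|c|$, and $v''$ is 1-Lipschitz by the ultrametric inequality.

By \eqref{eqTh}, the identity $\d\d\al=0$ reads
\[
\textstyle\sum_{\rm cyclic}\bigl[(\nabla_a\al)(\Th(v,v'))+\al\bigl((\pd_a\Th)(v,v')\bigr)\bigr]=0,
\]
where the sum is over cyclic permutations of the vectors $a,v,v'$. Take $|a|\le1$. Since $|\nabla_v\al|,|\nabla_{v'}\al|\le|\al|$, every term other than $(\nabla_a\al)(\Th(v,v'))$ has norm at most $|c||\al|$. So this term does too. By \eqref{eqTh} again, $|\nabla_{v''}\al|\le|\al|$. Thus $v''$ is admissible, and
\[
|\d\al(\pd,\pd')|=|c|\,|\al(v''(p_0))|\le|c|\,e'(p_0).\qedhere
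\]
\end{proof}

\subsection{Part (c): approximate primitives}\label{s34}

\emph{Step 1: a primitive with small logarithmic error.} Cover the fibre of $Y_x$ over $x$ by finitely many polydiscs. On each, let $t_1=0$ be a component of this fibre, and integrate $\al$ in the variable $t_1$ from $t_1=0$. By Proposition \ref{proplog} and the homotopy formula, this gives a holomorphic $f$ with $f\ls e$ and $|\al-\d f|_{\log}\ls re$.

A function which vanishes on $t_j=0$ has the same order there as its derivative by $t_j\pd_{t_j}$. Hence two such functions $f$ differ by $O(re)$. A partition of unity therefore gives a smooth $F_x$ near the fibre with
\begin{equation}\label{eqFx}
F_x\ls e,\qquad|\al-\d F_x|_{\log}\ls re.
\end{equation}
In particular $F_x$ satisfies \eqref{eqarc} for arcs starting at $x$.

\smallskip\noindent\emph{Step 2: a primitive with small Euclidean error.} Let $|s_j|$ be the norms of the canonical sections of the components of the divisor on $Y_x$, for smooth semialgebraic metrics. For large $M$, the functions $|\al|$, $\hat e^M$ and $|\al|^{2M}|s_j|$ are Lipschitz near $x$, by the \L ojasiewicz inequality. Apply Corollary \ref{corV} to them. Part (i) gives $u_x$ with $\d u_x-\al\ls r|\al|$.

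Consider the path $h_s(p)$ for $2^{-l-1}\le s\le2^{-l}$. Along it we have $r\ls2^{-l}r(p)$ and $e\ls e(p)$, and each $\log|s_j|$ stays in an interval of length $O(l+1)$. The paths form a subanalytic family. So in each polydisc, the moduli and arguments of the coordinates have a bounded number of intervals of monotonicity, and the arguments have bounded variation. Thus this part of the path has logarithmic length $O(l+1)$. Integrating \eqref{eqFx} and summing over $l$ gives $u_x-F_x\ls re$.

\smallskip\noindent\emph{Step 3: the leading term is algebraic.} Let $\tilde x\in Y$ lie over $x$. For each component $E_j$ through $\tilde x$, put $f_j=\al(t_j\pd_{t_j})/D_j$, using algebraic coordinates. We claim that
\begin{equation}\label{eqres}
F_x=f_j+o(e)\quad\text{at $\tilde x$.}
\end{equation}
Write $f_j=\rho_j\mu$, where $\mu=\prod t_j^{\lceil D_j\rceil}$ and $\rho_j$ is regular. On an arc $\ga$ from $\tilde x$ along which $t_j$ has order $n_j$, we have
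\begin{equation}\label{eqint}
\int_0^\tau\ga^*\al=\mu\cdot\Bigl(\frac{\sum n_jD_j\rho_j(\tilde x)}{\sum n_j\lceil D_j\rceil}+o(1)\Bigr).
\end{equation}
Suppose some $D_j$ is not an integer. Then $\mu=o(e)$ at $\tilde x$. The function $|F_x|/\hat e$ is continuous on $Y_x$, and by \eqref{eqint} it vanishes over $\tilde x$. So both sides of \eqref{eqres} are $o(e)$.

Suppose instead that all $D_j$ are integers. Then $F_x/\mu$ is continuous near the fibre of $Y_x$ over $\tilde x$. On this fibre it agrees locally with the holomorphic functions $f/\mu$ of Step 1. The fibre is compact and connected, so $F_x/\mu$ is constant on it. The positive integers $n_j$ in \eqref{eqint} are arbitrary, so every $\rho_j(\tilde x)$ equals this constant. This proves \eqref{eqres}.

The functions $f_j/\hat e$ are continuous on the real oriented blow-up of $Y$ along $E$. By \eqref{eqres}, their restrictions over the $E_j$ glue to a continuous function on its boundary. Extend this function continuously and multiply by $\hat e$. We obtain a function $F$ such that $u_x=F+o(e)$ at $x$, for every $x\in X$.

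\smallskip\noindent\emph{Step 4: patching.} Work near a compact subset of $X$. For each $k$, cover it by finitely many open sets on which some $u_x$ satisfies
\[
|\d u_x-\al|\le2^{-k}|\al|,\qquad|u_x-F|\le2^{-k}e.
\]
Average these with a partition of unity on $U$ to get $u_k$. The derivatives of the partition contribute $O(e)=o(|\al|)$. So $u_k$ satisfies both bounds, with $2^{1-k}$ in place of $2^{-k}$, on some set $\{e<\de_k\}$.

Take $\de_{k+1}\ll\de_k$. Choose a partition of unity $(\chi_k)$ on $(0,\de_2)$ with $\chi_k$ supported in $(\de_{k+2},\de_k)$ and $|\chi_k'(a)|\le1/a$. Put $u=\sum\chi_k(e)u_k$. Then $u=F+o(e)$. Since $\d e\ls|\al|$, the term $\sum\chi_k'(e)(u_k-F)\d e$ is $o(|\al|)$. So $\d u-\al=o(|\al|)$. Equation \eqref{eqarc} follows from Step 1, and (c) is proved.

\subsection{Part (d): models}

Choose $M$ with $\hat e^M=o(|\fb|)$, and put $\tilde\fb=\fb+(\hbar^M)$. Let $\cY$ be the normalized blow-up of $\tilde\fb\cdot(\fa+\hbar^N\tilde\fb)$, and put $\la=\hat e/|\hbar|$. Near a point with $\hbar=0$ there are two cases.
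\begin{itemize}
\item $|\fb|\ls|\hbar|^M$. Then $\la$ tends to $0$.
\item $\fb=\tilde\fb$ is invertible. Then $\cY$ maps to $Y$, and $\la^N=|\fa|/|\hbar^N\fb|$ extends continuously with values in $[0,\infty]$. It is finite exactly where $\fa\subseteq\hbar^N\fb$.
\end{itemize}
So $\la:\cY\to[0,\infty]$ is continuous, and $\la^{-1}(0),\la^{-1}(\infty)$ are Zariski closed. Put $\cY^\circ=\{\la<\infty\}$.

At a point of $V$ with $\la=0$, the function $u/\hbar$ tends to $0$. Consider a point with $\la>0$ which lies over $E_j$. There $f_j/\hbar$ is bounded, hence regular. By \eqref{eqres}, $u/\hbar$ has the same limit. Thus $u/\hbar$ extends continuously. The graph of $\bar f$ is closed and constructible, hence algebraic. This completes the proof of Theorem \ref{thmA}.

\section{Vanishing cycles of an almost closed 1-form}\label{s4}

The graph of $\bar f$ maps to $V$ by a finite homeomorphism. Replacing $V$ by this graph does not affect sheaves or Hodge modules, so we treat $\bar f$ as regular. Let $\pi:V\to X$ be the projection.

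\begin{dfn}
Let $\zeta$ be the coordinate on $\C$. For $?\in\{!,*\}$ put
\[
\cN=\psi_\hbar\bigl(A_{U\times\C^*}[d+1]\bigr)\big|_V,\qquad\cK_?=R(\pi,\bar f)_?\,\cN,\qquad M_?=\phi_\zeta(\cK_?).
\]
Thus $\cK_?$ is a complex on $X\times\C$, and $M_?$ is a complex on $X$ with a monodromy automorphism. For even $d$, the same formulae followed by the Tate twist $(d/2)$ define complexes $M^H_?$ of mixed Hodge modules.
\end{dfn}

The function $\bar f$ has weight $-1$ for the $\C^*$-action, so $\cK_?$ is monodromic. Any two models are dominated by a third, and nearby cycles commute with proper direct image. Hence $\cK_?$ is independent of the model.

By Lemma \ref{leme} and \eqref{eqarc}, $\cK_?$ is compatible with \'etale pullback. It also depends only on $\al$ modulo $\equiv$, because the integral of an element of $I^2\Om^1_U$ along an arc is $o(|\al|^2)=o(e)$.

\begin{thm}\label{thmB}
{\bf(a)} The natural map $M_!\to M_*$ is an isomorphism. Write $\PV_{U,\al}$ for this complex and $\HV_{U,\al}$ for its Hodge version. For any approximate primitive $u$, locally
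\[
\PV_{U,\al}\cong\bigl(R\Gamma_{\{\Re u\ge0\}}A_U[d]\bigr)\big|_X.
\]
Both objects are self-dual, for $\bD$ and $\bD^T$ respectively.

\smallskip\noindent{\bf(b)} $\PV_{U,\al}$ is perverse, with characteristic cycle $\cC$ and pointwise Euler characteristic $\nu_X$. In particular $\HV_{U,\al}\in\MHM(X;T_s,N)$.

\smallskip\noindent{\bf(c)} If $\al=\d f$ and $f|_{X^\red}=0$, then $\PV_{U,\al}\cong\PV_{U,f}$ and $\HV_{U,\al}\cong\HV_{U,f}$. These isomorphisms commute with monodromy and with \'etale maps preserving $f$.
\end{thm}

\subsection{Part (a): a topological description}\label{s41}

Put $w=\Re u$. For $c\in\R$ define
\[
N_c=\{w<c\hat e\},\qquad P_c=(R\Gamma_{U\sm N_c}A_U[d])|_X.
\]
There are maps $P_c\to P_{c'}$ for $c>c'$. We first show that $M_!\to M_*$ is the composite
\begin{equation}\label{eqlim}
\textstyle\varinjlim_{c>0}P_c\longrightarrow P_0\longrightarrow R\varprojlim_{c<0}P_c.
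\end{equation}

The map $(\pi,\la,\Re\bar f):V\to X\times[0,\infty)\times\R_s$ is proper. It extends over the ray $\hbar>0$ as $(y,\hat e/\hbar,w/\hbar)$. Let $\cG$ be the direct image of $\cN$. By proper base change, $\cG$ is the specialization along $U\times\{0\}$ of $(\id,\hat e,w)_*A_U[d]$, in the sense of \cite[\S 4.2]{KaSc}. It is conic, and supported where $|s|\ls\la$.

For a monodromic complex, $\phi_\zeta$ is the cohomology over $X$ of the strip $|\Re\zeta|\le1$ relative to its left edge. One may use either proper or arbitrary supports. So $M_*$ is the cohomology of $\cG$ on $\{|s|\le1\}$ relative to $\{s=-1\}$. For $M_!$ one takes cohomology relative to $\{s=-1\}\cup\{\la\ge1/c\}$, and lets $c\downarrow0$.

Each of these sets meets each ray in an interval, so we may replace it by the cone it generates. The strip becomes the half-plane. The two subsets become $\{s<0\}$ and $\{s\le c\la\}\sm\{0\}$. By \cite[Th.~4.2.3]{KaSc}, the cohomologies of $\cG$ relative to the cones $\{s<c\la\}$ interleave with the $P_c$ as $c$ varies. This gives \eqref{eqlim}.

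Next consider the flow of $-\bar\al/|\al|^2$ on $U\sm X$. Near $X$ it decreases $w$ at rate $1+o(1)$, and changes $e$ at a bounded rate. Fix a small $c>0$. For $\theta\in[0,1]$, let $g_\theta(p)$ be the result of flowing from $p$ for time $3\theta c\hat e(p)$.

Along this flow $\hat e$ changes by at most a factor $L$, independent of $c$. The distance travelled tends to $0$ as $p\to X$, since $e=o(|\al|)$. So $g_\theta$ extends by the identity on $X$. Near $X$ we have
\[
g_1(N_c)\subseteq N_{-c/L},\qquad g_\theta(N_c)\subseteq N_{Lc},\qquad g_\theta(N_0)\subseteq N_0,\qquad g_\theta(N_{-c})\subseteq N_{-c/L}.
\]
Pullback by $g_1$ thus gives maps $P_0\to P_c$ and $P_{-c/L}\to P_0$. By homotopy invariance, the composites $P_0\to P_c\to P_0$ and $P_0\to P_{-c/L}\to P_0$ are the identity. Likewise $P_{Lc}\to P_0\to P_c$ and $P_{-c/L}\to P_0\to P_{-c}$ are the transition maps.

Hence both systems in \eqref{eqlim} are essentially constant with value $P_0$, and both maps are isomorphisms. Duality commutes with $\psi_\hbar$ and $\phi_\zeta$, and exchanges $!$ with $*$. So $\bD M_!\cong M_*$ and $\bD^TM^H_!\cong M^H_*$, which proves (a).

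\subsection{Part (b): Morse groups}

Write $P=\PV_{U,\al}$, extended by zero to $U$. It is algebraically constructible by definition. By (B2) and \S\ref{s23}, it suffices to show that its Morse group along each stratum $Z\subseteq X$ is $A^m$ in degree $0$, where $m=m_Z\ge0$. We shall compute it using a function with $m$ critical points, all of index $d$.

A point is called \emph{regular} for a Lipschitz function if, near it, the derivative along some fixed vector has a positive lower bound. Such vectors patch to vector fields, so the deformation lemmas of Morse theory apply.

\smallskip\noindent\emph{Step 1: the perturbed forms.} Take a generic $(x,\xi)\in T_Z^*U$. Choose holomorphic coordinates $y=(y',y'')$ centred at $x$ with $Z=\{y''=0\}$, and dual coordinates $\eta=(\eta',\eta'')$. Regard $\xi$ as a linear function of $y''$.

Put $\hbar=t^n$, with $n$ sufficiently divisible, and normalize the family of graphs of $\al/\hbar$. Its special fibre is then generically reduced. So near $(x,-\xi)$ the graph is a disjoint union of $m$ sheets
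\[
y''=a_j(y',\eta'',t),\qquad\eta'=b_j(y',\eta'',t),
\]
with $a_j,b_j$ holomorphic and $O(t^2)$. Rescale $y$ so that this holds for $|y|\le4$ and $|\eta+\xi|\le c_1$, for some $c_1>0$. We may also assume that on this ball $|\d w-\Re\al|\le|\al|/10$, and that the part of $SS(P)$ with $|\eta-\xi|\le c_1$ lies in $T^*_ZU$. From now on $t>0$ is small, and $o(\cdot)$ refers to $t\to0$.

Fix $0<c\ll\ep\ll c_1$. Choose a smooth function $\kappa_t(\rho)$, equal to $1/t$ for $\rho\le t$ and to $1$ for $\rho\ge2$, with $-1\le\rho\kappa_t'/\kappa_t\le0$. For $\theta\in[0,1]$ put
\[
\varphi_\theta=\Re\Bigl(\xi+\ep\bigl(1-\theta+\theta\kappa_t(|y|)\bigr)\textstyle\sum y_i'^2\Bigr),\qquad\omega_\theta=\Re\al/\hbar+\d\varphi_\theta.
\]
Off the sheets, $|\omega_\theta|\ge c_1/2$. On the sheets, $y''=O(t^2)$, and the $y'$-component of $\omega_\theta$ has norm at least $\ep(1-\theta+\theta\kappa_t)|y'|-O(t^2)$. Also, points with $|\al|\ls\hbar$ tend to $X$. Hence
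\begin{equation}\label{eqreg}
\begin{gathered}
|\omega_\theta|\ge\ep|y|-o(1),\qquad|\omega_1|\ge\ep/2-o(1)\ \text{ for }|y|\ge t/2,\\
|\d w-\Re\al|/\hbar\le|\omega_\theta|/4+o(1).
\end{gathered}
\end{equation}

On $|y|\le t$ we have $\hbar\omega_1=\Re\be$, for the holomorphic form
\[
\be=\al+\hbar\,\d_y\bigl(\xi+\ep t^{-1}\textstyle\sum y_i'^2\bigr).
\]
On the $j$th sheet, $\be/\hbar=(b_j+2\ep y'/t,\ \eta''+\xi)$. So $\be$ has exactly $m$ zeros $p_j(t)=O(t^2)$, which are analytic in $t$. If $m>0$ then
\begin{equation}\label{eqdist}
\min\nolimits_j|y-p_j(t)|\ls t|\be|/\hbar\qquad\text{for }|y|\le t.
\end{equation}

\smallskip\noindent\emph{Step 2: the Morse group at finite $\hbar$.} Let $\chi$ be a bump function, equal to $1$ on $|y|\le3$ and supported in $|y|<4$. For $|c'|\le c$, the covector $\d(\varphi_0-c'\chi)$ can lie in $SS(P)$ only at $x$. So the Morse group is
\[
R\Gamma_{\rm c}(\{-c\chi<\varphi_0\le c\chi\},P).
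\]
Put $G=w/\hbar+\varphi_0$. We claim that for small $t$ this equals
\begin{equation}\label{eqpair}
R\Gamma\bigl(\{G<c\chi\},\{G<-c\chi\};A\bigr)[d].
\end{equation}

For an open set $\Om\subseteq U\times\R_s\times\{\hbar>0\}$, let $\Psi(\Om)$ be the restriction to $\hbar=0$ of the derived direct image of $A_\Om[d]$. Put $\Om_1=\{w<\hbar s\}$ and $\Om_2=\{w<0\}$.

The map $\Psi(\Om_1\cup\Om_2)\to\Psi(\Om_1)$ is an isomorphism. On stalks with $s\ge0$ this is immediate. For $s<0$, use the flow of \S\ref{s41} for time $2\hbar|s|$. It moves points of $\{w<0\}$ by $o(1)$, since the \L ojasiewicz inequality gives $|w|\ls e\ls|\al|^{1+\de}$ for some $\de>0$.

On $s\ge0$, the complex $\Psi(\Om_1\cup\Om_2)$ is $A_{\{w\le0\}}[d]$. Since $w$ is regular off $X$, we get a triangle
\[
P\boxtimes A_{[0,\infty)}\longrightarrow\Psi(\Om_1)\longrightarrow\Psi(\Om_2),
\]
whose last term is pulled back from $U$. Substitute $s=a\pm c\chi-\varphi_0$, with $a\in\R$ a new variable, and take the fibre of the restriction map between the two signs. At $a=0$ this fibre is $P\otimes A_{\{-c\chi<\varphi_0\le c\chi\}}$.

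Everything here is supported in $|y|\le4$. By proper base change, the Morse group is therefore the limit, over neighbourhoods of $(a,\hbar)=(0,0)$, of the cohomology of the pair $(\{G<a+c\chi\},\{G<a-c\chi\})$, shifted by $d$. By \eqref{eqreg}, the critical points of $G\mp c\chi$ tend to $x$ and have $|\al|\ls\hbar$. So $G\to0$ at these points, and the boundaries of the pair are regular. The cohomology of the pair is thus locally constant in $(a,\hbar)$, which proves the claim.

\smallskip\noindent\emph{Step 3: improving $w$ near the zeros of $\be$.} We construct $w_t$, equal to $w$ for $|y|\ge t$, such that $w_t-w=o(|\al|+\hbar)$ and
\begin{equation}\label{eqwt}
\d w_t-\Re\al=\begin{cases}o(|\al|+\hbar),&|y|\le t,\\ O(t|\be|),&|y|\le t/2.\end{cases}
\end{equation}
This step is not needed if $m=0$. Work on the real cone $T=\{(y,t):|y|<t\}$, with derivatives taken in all variables. Put $\varpi=(\al-\be)\circ\Th$. Then $\d\al-\varpi\ls|\be|$, while $\varpi\ls\hbar$ and $\nabla\varpi\ls\hbar/t$.

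We subtract exact forms from $\varpi$ to make it vanish along the arcs $(p_j(t),t)$, one at a time. Put $\ell_1=t/4$. For $j>1$, let $\ell_j(t)$ be a monomial comparable to $\min_{i<j}|p_j-p_i|$ and less than half of it. Put $\tilde y=y-p_j(t)$. Let $\chi_j$ be a fixed semialgebraic $C^2$ bump function of $\tilde y/\ell_j$, equal to $1$ near $0$ and supported in the unit ball.

Suppose the current form vanishes on the earlier arcs and has derivative $O(\hbar/t)$. Along the $j$th arc write it as $B(\d\tilde y,\d\tilde y)+B'(\d\tilde y)\wedge\d t$. Then $B,B'$ are Puiseux series in $t$ of size $O(\hbar\ell_j/t)$. Subtract $\d\Lambda_j$, where
\[
\Lambda_j=\chi_j\cdot\bigl(\tfrac12B(\tilde y,\d\tilde y)+B'(\tilde y)\d t\bigr).
\]
The result vanishes on the $j$th arc, and is unchanged near the earlier ones. The derivatives of $\Lambda_j$ of order $l\le2$ are $O(\hbar\ell_j^{2-l}/t)$, so the induction continues. With $\Lambda=\sum\Lambda_j$, equation \eqref{eqdist} gives
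\[
\d(\al-\Lambda)\ls|\be|,\qquad\Lambda\ls\hbar t,\qquad\nabla\Lambda\ls\hbar.
\]

In the same way we make the $\d y$-components of $\Lambda$ vanish on the arcs. At the $j$th stage they are $O(\hbar\ell_j)$ on the $j$th arc, and we subtract the differential of $\chi_j$ times the corresponding linear function of $\tilde y$. This gives $g$ with $\d g\ls\hbar t$ and $\nabla\d g\ls\hbar$. By \eqref{eqdist}, the $\d y$-components of $\Lambda-\d g$ are $O(t|\be|)$.

Corollary \ref{corV}(i) gives $u'$ on $T$ with $\d u'-(\al-\Lambda)\ls t|\be|$. So $w'=\Re(u'+g)$ satisfies $\d_yw'-\Re\al\ls t|\be|$. The full differential of $w'-w$ is $o(|\al|+\hbar)$. By Corollary \ref{corV}(ii), $w'-w=o(t(|\al|+\hbar))$. Interpolating between $w'$ and $w$ on $t/2\le|y|\le t$ now gives $w_t$.

\smallskip\noindent\emph{Step 4: conclusion.} Put $G_\theta=((1-\theta)w+\theta w_t)/\hbar+\varphi_\theta$. By \eqref{eqreg} and \eqref{eqwt}, the critical points of $G_\theta-c'\chi$ for $|c'|\le c$ tend to $x$, and $G_\theta\to0$ at them. So we may replace $G=G_0$ by $G_1$ in \eqref{eqpair}. The same estimates show that the only critical points of $G_1-c'\chi$ are the $p_j$.

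By \eqref{eqdist}, all singular values of $\nabla\be(p_j)$ are at least a constant times $\hbar/t$. Its antisymmetric part is $O(\hbar)$. So its symmetric part $S$ is nondegenerate, and near $p_j$ the form $\hbar\,\d G_1$ agrees with $\d\Re\frac12S(\tilde y,\tilde y)$ up to a small relative error. The linear homotopy between these two functions has $p_j$ as a uniformly isolated critical point. So $p_j$ contributes like a Morse point of index $d$. Thus \eqref{eqpair} is $A^m$ in degree $0$, which proves (b).

\subsection{Part (c): exact forms}

By \eqref{eqarc} and curve selection, $f=O(e)$. So $f/\hbar$ is regular on $\cY^\circ$, and $f$ is an approximate primitive. Choose a model on which $f/\hbar$ is a morphism to $\mathbb P^1$. Let $V'\supseteq V$ be the part of the special fibre where it is finite.

The map $V'\to U\times\C$ is proper. So the direct image $\cK'$ of the nearby cycles on $V'$ is the Verdier specialization of $(\id,f)_*A_U[d]$. Specialization preserves vanishing cycles, for sheaves \cite{Verd} and for mixed Hodge modules \cite[\S 2.30]{Sait}. Restriction from $V'$ to $V$ therefore gives a morphism
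\[
\phi_f(A_U[d])\cong\phi_\zeta\cK'\longrightarrow M_*,
\]
and its Hodge version. This is the second map in \eqref{eqlim} for $u=f$, so it is an isomorphism over $X$. It is natural by construction.

\section{Symmetries and stabilization}

A \emph{morphism of charts} $\Xi:(U,\al)\to(U',\al')$ is an \'etale map with $\Xi^{-1}(X')=X$ as schemes and $\Xi^*\al'\equiv\al$. By \S\ref{s4} it induces an isomorphism $\PV_\Xi:\PV_{U,\al}\to\Xi|_X^*\PV_{U',\al'}$. This is functorial, respects monodromy and duality, and lifts to $\HV$ in even dimension.

\begin{thm}\label{thmC}
{\bf(a)} There is an isomorphism $\PV_{U\times\C^2,\al+\d q}\cong\PV_{U,\al}$, which respects monodromy and morphisms of charts, and lifts to $\HV$.

\smallskip\noindent{\bf(b)} Let $\Xi,\Xi':(U,\al)\to(U',\al')$ be morphisms with $\Xi|_X=\Xi'|_X$. Then $\de=\det(\d\Xi'^{-1}\d\Xi)|_{X^\red}$ takes values in $\{\pm1\}$, and $\PV_\Xi=\de\cdot\PV_{\Xi'}$.
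\end{thm}

We need the following form of the splitting lemma.

\begin{lem}\label{lemsplit}
\'Etale locally near $x\in X$ we may write $U=U_0\times\C^k$, with $X\subseteq U_0\times\{0\}$ and $\al\equiv\al_0+\d q$. Here $(U_0,\al_0)$ is a chart with zero scheme $X$ and $H_{\al_0}(x)=0$.
\end{lem}

\begin{proof}
Choose coordinates $(y,z)$ such that the $y$-directions span the kernel of $H_\al(x)$. Replacing $z_i$ by $\al(\pd_{z_i})$, we may assume $I=I_0+(z)$ with $I_0\subset\cO_{U_0}$. Modulo $\equiv$ we may also take the coefficients of $\al$ to be affine in $z$.

Let $f$ be the radial integral of $\al$ in the variables $z$. Since $\d\al\in I\Om^2_U$, the homotopy formula gives $\al\equiv\al|_{U_0}+\d f$. Here $f=a(y)\cdot z+Q_y(z)$, with $a_i\in I_0$ and $Q_y$ a nondegenerate quadratic form. Complete the square and diagonalize. This writes $f=q(z')+g(y)$, with $z'_i\in I$ and $g\in I_0^2$. Take $\al_0=\al|_{U_0}+\d g$.
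\end{proof}

\subsection{Part (a): stabilization}

Put $\hbar=h^2$, which does not change nearby cycles, and rescale $z$ by $h$. By Lemma \ref{leme}, the region where $(e+|z|^2)/|\hbar|$ is bounded becomes $(\cY^\circ\times_\C\C_h)\times\C^k$, up to proper modification. The leading term is $\bar f+q$. Hence
\begin{equation}\label{eqconv}
\cK_!(\al+\d q)\cong R(\pi,\bar f+q)_!\bigl(\cN\boxtimes A_{\C^k}[k]\bigr).
\end{equation}
For $k=2$ fix a factorization $q=z_+z_-$. The open set $z_+\ne0$ contributes a complex pulled back from $X$, which $\phi_\zeta$ kills. The closed set $z_+=0$ contributes $\cK_!(\al)(-1)$. The twist $(-1)$ cancels the increase of $d/2$ by $1$. This proves (a).

\subsection{Part (b): the action of symmetries}

The statement is local in the analytic topology. So let $\Xi$ be an automorphism of the germ $(U,x)$ which fixes $X$ and satisfies $\Xi^*\al\equiv\al$. Take $\al=\al_0+\d q$ as in Lemma \ref{lemsplit}.

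The derivative $\d\Xi(x)$ is the identity on $T_xX=T_xU_0$, and preserves $H_\al(x)$. So it induces some $B\in{\rm O}(k,\C)$ on the quotient $\C^k$, and its determinant is $\det B=\pm1$.

By \eqref{eqconv}, $\cK_!(\al)$ is the additive convolution of $\cK_!(\al_0)$ with $Rq_!A[k]$. On monodromic complexes, $\phi_\zeta$ is a stalk of the Fourier--Sato transform, so it turns convolution into tensor product \cite[\S 3.7]{KaSc}. Hence $\id\times B$ acts on $\PV_{U,\al}$ as $B$ acts on the vanishing cycles of $q$. This is multiplication by $\det B$ \cite[Ex.~2.16]{BBDJS}. We may therefore assume $B=1$, and must show that $\Xi$ acts trivially.

Write $\Xi=\id+v$ and $\Xi_\theta=\id+\theta v$, for $\theta\in[0,1]$. The $\Xi_\theta$ are automorphisms of the germ which fix $X$, so $|\al|\circ\Xi_\theta\approx|\al|$. They move points by $O(|\al|)$, so $e\circ\Xi_\theta\approx e$ by Theorem \ref{thmA}(a).

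The $y$-components of $v$ lie in $I$, and its $z$-components lie in $I_0+\fm_xI$. Since $H_{\al_0}(x)=0$, the integral of $\al$ along the segment from $p$ to $\Xi_\theta(p)$ is
\[
O\bigl(|\al_0||\al|+r|\al|^2\bigr).
\]
By Lemma \ref{leme} this is $o(e)$ at $x$. Thus $u\circ\Xi_\theta-u=o(e)$ at $x$, uniformly in $\theta$.

Fix a small $c>0$. Near $x$, every $\Xi_\theta$ then maps $N_{-c}$ into $N_{-c'}$, for some $0<c'<c$. So $\Xi^*:P_{-c'}\to P_{-c}$ is the transition map. By \S\ref{s41}, $M_*\to P_{-c}$ is a split monomorphism. Hence $\Xi$ acts on $M_*$ as the identity near $x$.

\section{Mixed Hodge modules on almost d-critical loci}\label{s6}

\subsection{Almost d-critical structures}

\begin{dfn}
A chart on a scheme $X$ is a chart $(U,\al)$ whose zero scheme is identified with an open subscheme $R\subseteq X$. Two charts are \emph{compatible} if, after stabilization, they are related \'etale locally on their overlap by morphisms of charts inducing the identity of $X$. An \emph{almost d-critical structure} on $X$ is a maximal family of compatible charts which covers $X$.

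Fix a large even $d$, so that the charts of dimension $d$ cover $X$. Glue the bundles $K_U^{\otimes2}|_{R^\red}$ by the functions $(\det\d\Xi)^2$, using $\d z_1\wedge\dots\wedge\d z_k$ under stabilization. By Theorem \ref{thmC}(b) these functions do not depend on $\Xi$. So we get a line bundle $K_X$ on $X^\red$, independent of $d$.

An \emph{orientation} is a square root $K_X^{1/2}$. Given one, let $Q_{U,\al}$ be the principal $\Z/2\Z$-bundle on $R$ of local isomorphisms $K_X^{1/2}\to K_U|_{R^\red}$ whose square is the given identification.
\end{dfn}

\begin{prop}\label{propex}
{\bf(i)} A d-critical structure $s$ defines an almost d-critical structure, with $K_X\cong K_{X,s}$.

\noindent{\bf(ii)} A symmetric obstruction theory $\cE\to\mathbb L_X$ defines an almost d-critical structure, with $K_X\cong\det\cE|_{X^\red}$.
\end{prop}

\begin{proof}
For (i), use the charts $(U,\d f)$ coming from critical charts. By \cite[Th.s 5.1(i), 6.3]{BBDJS}, any two critical charts become \'etale locally isomorphic after stabilization. The identification of $K_X$ follows from \cite[Th.~6.4]{BBDJS}.

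For (ii), use the charts given by (B1). By Lemma \ref{lemsplit} it suffices to compare two whose Hessians vanish at $x$. Both are minimal embeddings at $x$. So we may assume they are forms $\al,\be$ on the same $U$.

Represent the isometry $\cE_\al\to\cE_\be$ by a chain map. It commutes up to homotopy with the maps to $[I/I^2\to T^*U|_X]$. This homotopy lifts along the surjection $\be:TU|_X\to I/I^2$. So we may take the chain map to be $(J,\id)$, with $\al\equiv J^t\be$.

Write $H=H_\be$. The isometry condition says that $(J,J^t)$ is homotopic to the identity of $\cE_\be$. That is, $J=1+CH$ and $J^t=1+HC$ for some matrix $C$. Transposing gives $HC=HC^t$, so we may take $C$ symmetric. Then $\al\equiv(1+HC)\be$.

Lift $C$ and $H$ to symmetric matrices on $U$. Since $H(x)=0$, the equation $2S+SHS=C$ has a symmetric solution $S$ \'etale locally near $x$. The map $\Xi=\id+S\be$ is \'etale at $x$ and fixes $X$. It satisfies
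\[
\Xi^*\be\equiv(1+HS)^2\be=(1+HC)\be\equiv\al.
\]
So the charts are compatible.

Finally, $\det\cE_\al=K_U^{\otimes2}|_X$, and $\Xi$ induces an isometry with determinant $(\det\d\Xi)^2$. An isometric automorphism of a symmetric obstruction theory acts trivially on $h^0(\cE|_x)=T_x^*X$, hence also on its dual $h^{-1}(\cE|_x)$. So its determinant is $1$ on $X^\red$. Thus $K_X$ and $\det\cE|_{X^\red}$ have the same transition functions.
\end{proof}

\subsection{The main result}

\begin{thm}\label{thmD}
Let $X$ be a $\C$-scheme with an oriented almost d-critical structure. For instance, $X$ may have a symmetric obstruction theory $\cE$ and a square root of $\det\cE|_{X^\red}$.

Then $X$ carries a perverse sheaf $P_X$ over $A$ with a monodromy automorphism, and a mixed Hodge module $H_X\in\MHM(X;T_s,N)$ which lifts it for $A=\Q$. Both are determined up to canonical isomorphism, and have the following properties.
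\begin{itemize}
\item[\bf(i)] For each chart of even dimension, $H_X|_R\cong\HV_{U,\al}\otimes_{\Z/2\Z}Q_{U,\al}$, and similarly for $P_X$.
\item[\bf(ii)] $P_X\cong\bD P_X$ and $H_X\cong\bD^TH_X$.
\item[\bf(iii)] The pointwise Euler characteristic of $P_X$ is $\nu_X$.
\item[\bf(iv)] For an oriented d-critical locus, $P_X$ and $H_X$ are isomorphic to the objects of \cite[Th.~6.9]{BBDJS}, compatibly with monodromy.
\end{itemize}
\end{thm}

Every chart is oriented by $K_U$. So the theorem applies to the examples of \cite{PaTh}, which admit no d-critical structure. Combining (iii) with Behrend's formula $\deg[X]^{\rm vir}=\chi(X,\nu_X)$ from \cite{Behr} gives:

\begin{cor}
Let $X$ be a proper $\C$-scheme with an oriented symmetric obstruction theory. Then the groups $\mathbb H^k(X,H_X)$ are graded polarizable mixed Hodge structures with quasi-unipotent monodromy. The underlying vector spaces in degrees $k$ and $-k$ are dual, and
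\[
\textstyle\sum_k(-1)^k\dim\mathbb H^k(X,H_X)=\deg[X]^{\rm vir}.
\]
\end{cor}

\begin{rem}\label{remend}
For d-critical loci, the duality in \cite{BBDJS} is a strong polarization. In particular, the weight filtration is a shifted monodromy filtration. We do not prove this for general almost closed forms. It is not needed for gluing, since we work with algebraic mixed Hodge modules.
\end{rem}

\subsection{Proof of Theorem \ref{thmD}}

Let $(U,\al)$ and $(U',\al')$ be charts of even dimension. \'Etale locally on their overlap, choose a morphism $\Xi$ between stabilizations of even dimension. By Theorem \ref{thmC}(a) it identifies $\PV_{U,\al}$ with $\PV_{U',\al'}$. Through $\det\d\Xi$ it also identifies $Q_{U,\al}$ with $Q_{U',\al'}$.

Consider the tensor product of these two identifications. It does not change under further stabilization, by the naturality in Theorem \ref{thmC}(a). By Theorem \ref{thmC}(b), a different choice of $\Xi$ changes both factors by the same sign. So the product is independent of $\Xi$. It descends to an isomorphism
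\[
\PV_{U,\al}\otimes_{\Z/2\Z}Q_{U,\al}\longrightarrow\PV_{U',\al'}\otimes_{\Z/2\Z}Q_{U',\al'}\qquad\text{on }R\cap R'.
\]
These isomorphisms satisfy the cocycle condition, since morphisms of charts compose. The objects are perverse by Theorem \ref{thmB}(b). So they glue to a perverse sheaf $P_X$ with monodromy, by \cite[Th.~2.7]{BBDJS}.

The gluing maps lift to mixed Hodge modules \'etale locally, hence globally. Take a finite cover by charts, with modules $H_a=\HV_{U_a,\al_a}\otimes Q_{U_a,\al_a}$. Let $j_a$ and $j_{ab}$ be the inclusions of the affine open sets $R_a$ and $R_a\cap R_b$. Put
\[
H_X=\ker\Bigl(\textstyle\bigoplus_aj_{a*}H_a\longrightarrow\bigoplus_{a,b}j_{ab*}(H_a|_{R_a\cap R_b})\Bigr).
\]
This is a mixed Hodge module with realization $P_X$. It satisfies (i), which determines it up to canonical isomorphism. Part (iii) follows from Theorem \ref{thmB}(b).

Now stabilize the finitely many charts to one large even dimension, so that they are related directly by morphisms $\Xi$. The dualities of Theorem \ref{thmB}(a) commute with these morphisms. So they glue, which proves (ii).

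For (iv), take critical charts in this cover. In large dimension we may choose the $\Xi$ to preserve the potentials. The objects of \cite[Th.~6.9]{BBDJS} are then glued from the twisted vanishing cycles by the maps induced by $\Xi$ and $\det\d\Xi$. Theorem \ref{thmB}(c) identifies these gluing data with ours. \qed

\begin{thebibliography}{99}
\bibitem{Behr} K. Behrend, {\it Donaldson--Thomas type invariants via microlocal geometry}, Ann. of Math. 170 (2009), 1307--1338.

\bibitem{BBBJ} O. Ben-Bassat, C. Brav, V. Bussi and D. Joyce, {\it A `Darboux Theorem' for shifted symplectic structures on derived Artin stacks, with applications}, Geom. Topol. 19 (2015), 1287--1359.

\bibitem{BBDJS} C. Brav, V. Bussi, D. Dupont, D. Joyce and B. Szendr\H oi, {\it Symmetries and stabilization for sheaves of vanishing cycles}, with an appendix by J. Sch\"urmann, J. Singul. 11 (2015), 85--151. arXiv:1211.3259.

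\bibitem{FeSh} C. Fefferman and P. Shvartsman, {\it Sharp finiteness principles for Lipschitz selections}, Geom. Funct. Anal. 28 (2018), 1641--1705.

\bibitem{HHM} D. Haskell, E. Hrushovski and D. Macpherson, {\it Stable domination and independence in algebraically closed valued fields}, Lecture Notes in Logic 30, Cambridge University Press, 2008.

\bibitem{HHR} B. Hennion, J. Holstein and M. Robalo, {\it Gluing invariants of Donaldson--Thomas type, Part I: the Darboux stack}, arXiv:2407.08471.

\bibitem{Joyc} D. Joyce, {\it A classical model for derived critical loci}, J. Differential Geom. 101 (2015), 289--367. arXiv:1304.4508.

\bibitem{KaSc} M. Kashiwara and P. Schapira, {\it Sheaves on manifolds}, Springer, 1990.

\bibitem{KKPS} A.A. Khan, T. Kinjo, H. Park and P. Safronov, {\it Perverse pullbacks}, arXiv:2510.16563.

\bibitem{KiLi} Y.-H. Kiem and J. Li, {\it Categorification of Donaldson--Thomas invariants via perverse sheaves}, arXiv:1212.6444.

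\bibitem{Most} T. Mostowski, {\it Lipschitz equisingularity}, Dissertationes Math. 243, 1985.

\bibitem{PaTh} R. Pandharipande and R.P. Thomas, {\it Almost closed 1-forms}, Glasg. Math. J. 56 (2014), 169--182.

\bibitem{Sait} M. Saito, {\it Mixed Hodge modules}, Publ. RIMS 26 (1990), 221--333.

\bibitem{Schu} J. Sch\"urmann, {\it Topology of singular spaces and constructible sheaves}, Birkh\"auser, 2003.

\bibitem{Vale} G. Valette, {\it Poincar\'e duality for $L^p$ cohomology on subanalytic singular spaces}, Math. Ann. 380 (2021), 781--823.

\bibitem{Verd} J.-L. Verdier, {\it Sp\'ecialisation de faisceaux et monodromie mod\'er\'ee}, Ast\'erisque 101--102 (1983), 332--364.
\end{thebibliography}
\end{document}
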